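\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fa}{{\mathfrak a}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Toroidalization of birational morphisms of 3-folds in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $f:X\rightarrow Y$ be a dominant morphism of nonsingular varieties over an algebraically closed field $\kk$, and let $D_Y$ and $D_X=f^{-1}(D_Y)$ be simple normal crossing (SNC) divisors. One calls $f$ toroidal if at every point it is formally isomorphic to a toric morphism, with $D_X$ and $D_Y$ as the toric boundaries (\cite{KKMS}, \cite{AK}). The toroidalization problem (Problem 6.2.1 of \cite{AKMW}) asks, for a given $f$, for a commutative diagram
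\begin{equation}\label{eqD}
\begin{array}{rcl}
X'&\stackrel{f'}{\rightarrow}&Y'\\
\Phi\downarrow&&\downarrow\Psi\\
X&\stackrel{f}{\rightarrow}&Y
\end{array}
\end{equation}
in which $f'$ is toroidal and $\Phi$, $\Psi$ are products of blow ups with nonsingular centers.

In characteristic zero, Cutkosky solved this problem for birational morphisms of 3-folds \cite{C1}. He then did so with prescribed boundary divisors \cite{C2}, and for all dominant morphisms of 3-folds \cite{C3}. Results in all dimensions, again in characteristic zero, include toroidalization by more general modifications (\cite{AK}, \cite{ATW}), local monomialization (\cite{C6}, \cite{BB}) and toroidalization of locally toroidal morphisms \cite{Ah}.

In positive characteristic even local monomialization fails, for separable morphisms of surfaces \cite{C5}. The counterexamples come from wild ramification, and they leave the birational case open. Birational morphisms of surfaces are products of blow ups \cite{Ab1}, and those with fibers of dimension at most one are treated by Danilov \cite{D}. The proof in \cite{C1} does not carry over to positive characteristic, since it toroidalizes projections to surfaces and extracts roots of units.

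We remove the hypothesis on the characteristic.

\begin{Theorem}\label{TheoremA}
Let $f:X\rightarrow Y$ be a proper birational morphism of nonsingular 3-folds over an algebraically closed field $\kk$ of any characteristic. Then there is a diagram (\ref{eqD}) in which $\Phi$ and $\Psi$ are products of blow ups of points and nonsingular curves, and $f'$ is toroidal for SNC divisors $D_{Y'}$ and $D_{X'}=f'^{-1}(D_{Y'})$.

Suppose further that SNC divisors $D_Y$ and $D_X=f^{-1}(D_Y)$ are given, and that $f$ is an isomorphism over $Y-D_Y$. Then we can take $D_{Y'}=\Psi^{-1}(D_Y)$, and every center to be a curve which lies in the preimage of $D_Y$ and makes SNCs with it.
\end{Theorem}

In characteristic zero singular 3-folds can first be resolved by \cite{H1}, so we also obtain a new proof of the main theorem of \cite{C1}.

The strong factorization problem of Hironaka and Abhyankar asks whether a birational map of complete nonsingular varieties is a sequence of blow ups followed by a sequence of blow downs, all with nonsingular centers. Tschinkel and Zhang \cite{TZ} have recently proved the toric case, Oda's conjecture, in dimension 3. Using Cutkosky's theorem they deduce strong factorization for projective 3-folds in characteristic zero. Their combinatorial theorem and Theorem \ref{TheoremA} settle the problem for 3-folds in every characteristic.

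\begin{Corollary}\label{CorB}
Let $X\dashrightarrow Y$ be a birational map of complete nonsingular 3-folds over an algebraically closed field of any characteristic, which is an isomorphism on an open set $U$. Then it factors as $X\leftarrow Z\rightarrow Y$, where both morphisms are products of blow ups of points and nonsingular curves disjoint from $U$.
\end{Corollary}

Theorem \ref{TheoremA} does not depend on \cite{TZ}. Our argument uses the ground field, and we do not treat mixed characteristic.

\section{An outline of the proof}

Starting from $X_0=Y$ and $X_1=X$, we construct a tower
$$
\cdots\rightarrow X_3\rightarrow X_2\rightarrow X_1\rightarrow X_0
$$
in which each $X_{n+2}\rightarrow X_n$ is a product of blow ups of nonsingular curves. For $n\ge1$, we obtain $X_{n+2}$ from $X_n$ by making the ideals of the centers of $X_{n+1}\rightarrow X_{n-1}$ invertible, one after the other. We show that if this is done economically, then $X_{n+1}\rightarrow X_n$ is toroidal for some $n$.

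\vskip .1truein
\noindent{\bf Step 1.} (Theorem \ref{TheoremForm}) Birationality restricts the initial forms of functions. In particular, at a point on only one boundary component, the initial form of a polynomial in two suitable parameters of the target is a unit or a power of the equation of a nonsingular curve. This takes the place of the Jacobian computations of characteristic zero. The proof uses MacLane's expansions \cite{M}, and is modeled on the weighted leading form argument for Rentschler's theorem \cite{Re}.

\vskip .1truein
\noindent{\bf Step 2.} (Section \ref{SecTubes}) Along a valuation, a sequence of blow ups of curves breaks into elementary pieces, which we call tubes. We fix parameters $u,v,w$ on $Y$ and measure tubes by degrees in $w$. The projection given by $u,v$ is used only to define these degrees, and is never made toroidal.

\vskip .1truein
\noindent{\bf Step 3.} (Theorem \ref{TheoremPrin}) We make the ideal of one center invertible by blowing up curves only. A blow up may go further than the ideal requires. The excess has to be matched in the next round, on the other side.

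\vskip .1truein
\noindent{\bf Step 4.} (Section \ref{SecTor}) An excess forces a drop in degree, so the process stops along each valuation. As in \cite{C1}, we pass from valuations to varieties by compactness of the Zariski--Riemann manifold.

\section{Notation}

The field $\kk$ is algebraically closed, of any characteristic. Varieties are separated and points are closed. We fix a nonsingular 3-fold $Y$ with an SNC divisor $D_Y$, and put $U=Y-D_Y$ and $K=\kk(Y)$.

A \emph{model} is a nonsingular variety $X$ with a proper birational morphism to $Y$ which is an isomorphism over $U$, such that the boundary $D_X=X-U$ is an SNC divisor. As in \cite{C1}, an \emph{$i$-point} is a point on exactly $i$ components of $D_X$, and a \emph{2-curve} is a component of the intersection of two of them. A \emph{possible center} is a point of $D_X$, or a nonsingular curve in $D_X$ which makes SNCs with $D_X$.

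A curve which is a possible center but not a 2-curve will be called \emph{free}. A \emph{curve sequence} is a finite sequence of blow ups of 2-curves and free curves.

We use the following known facts.
\begin{enumerate}
\item[(F1)] Let $\cI\ne0$ be an ideal sheaf and $D$ an SNC divisor on a nonsingular 3-fold. There is a sequence of blow ups of points and nonsingular curves, lying over the zero set of $\cI$ and making SNCs with the total transforms of $D$, after which $\cI$ is invertible with SNC support (\cite{Ab2}; Theorems 1.2 and 1.3 of \cite{C4} and their proofs). Also, a proper birational morphism which is an isomorphism over an open set is dominated by the blow up of an ideal sheaf which is trivial on that set, and a product of such blow ups is again one \cite{RG}.
\item[(F2)] Blow ups of 2-curves and 3-points are the star subdivisions of the cone complex of $(X,D_X)$ \cite{KKMS}. Every rational subdivision of this complex is refined by a sequence of blow ups of 2-curves. In particular, such a sequence makes invertible any ideal sheaf which is locally generated by monomials in the boundary equations (\cite{DP}; Section 3 of \cite{C1}).
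\item[(F3)] A valuation dominating a noetherian local domain of dimension $d$ has rational rank at most $d$. In an extension of valued fields, the increase of the rational rank plus the residual transcendence degree is at most the transcendence degree \cite{Ab1}.
\end{enumerate}

The letter $\nu$ always denotes a valuation of $K$ with residue field $\kk$ which has a center on $D_Y$. Let $p$ be its center on a model $X$. We call $\nu$ \emph{simple} on $X$ if the values of the boundary equations at $p$ are rational multiples of each other. Then the center becomes a 1-point after blowing up 2-curves, and we denote its local ring by $S(X,\nu)$. This ring is obtained from $\cO_{X,p}$ by adjoining the Laurent monomials in the boundary equations which have nonnegative value, and localizing at the center of $\nu$. It is unchanged by blow ups of 2-curves.

Every point of $D_X$ is the center of a simple valuation. If $X'$ dominates $X$ and $\nu$ is simple on $X'$, then $\nu$ is simple on $X$, and $S(X',\nu)$ dominates $S(X,\nu)$.

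A \emph{1-ring} is the local ring $S$ of a model at a 1-point. \emph{Parameters} of $S$ are regular parameters $x,y,z\in S$ such that $x=0$ is the boundary.

\section{Initial forms}

Let $S$ be a 1-ring with parameters $x,y,z$, and let $s\ge0$ be rational. The \emph{level ring} $O_s$ is the localization of
$$
S[x^iy^j\mid j\ge0,\ i+js\ge0]
$$
at the maximal ideal generated by $z$ and those of these monomials which are different from $1$. It is normal and $O_0=S$. Its completion $\hat O_s$ consists of the power series in $z$ and these monomials.

Let $\ord_s$ be the valuation on $\hat O_s[1/x]$ giving $x,y,z$ the weights $1,s,0$. It belongs to the unique height one prime containing $x$. The initial form of $g\ne0$ is
$$
\ini_s(g)=\sum_j a_j(z)x^{\ord_s(g)-js}y^j .
$$
Such a form is a \emph{unit} if $a_0(0)\neq0$, and $\sim$ denotes equality up to a unit form. We call $g$ \emph{monomial} if $\ini_s(g)\sim1$. This says that $g$ is a power of $x$ times a unit of $\hat O_s$, or equivalently that $g$ is a unit of $\hat O_s[1/x]$. Monomial elements have integral values, so $O_s$ is not a 1-ring when $s\notin\ZZ$. For $0\ne g\in O_s$ and $r\ge0$,
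\begin{equation}\label{eqP}
(g,x^r)O_s\text{ is not principal}\iff g\text{ is not monomial and }\ord_s(g)<r .
\end{equation}

\begin{Lemma}\label{LemmaUFD}
Suppose that $O_s$ dominates the local ring $R$ of a model $X$ at a point of $D_X$.
\begin{enumerate}
\item[1.] The boundary equations of $R$ are monomial in $O_s$. Every nonzero element of $O_s[1/x]$ is an element of $R$ times a monomial element.
\item[2.] If $\nu$ dominates $O_s$, then $\nu$ is simple on $X$ and $O_s$ dominates $S(X,\nu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The local rings of $O_s[1/x]$ are local rings of the scheme $U$. They are therefore localizations of $R$ at primes in $U$, and the boundary equations are units in them. Write an element of $O_s[1/x]$ as a quotient of coprime elements of the factorial ring $R$. The denominator lies in no height one prime of $O_s[1/x]$, so it is a unit there. This proves 1, and 2 follows from the description of $S(X,\nu)$.
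\end{proof}

\begin{Lemma}\label{LemmaComp}
Let $O'$ be any level ring which dominates $S$. Write $\ord'$ and $\ini'$ for its valuation and initial forms, scaled so that $\ord'(x)=1$. Suppose that $y$ is not monomial in $O'$, and let $s=\ord'(y)$. Then $O'$ dominates $O_s$. If $\ini_s(g)\sim y^k$, then $\ord'(g)=\ord_s(g)$ and $\ini'(g)\sim\ini'(y)^k$.
\end{Lemma}

\begin{proof}
A monomial $x^iy^j\ne1$ of $O_s$ has value $i+js\geq 0$. If the value is zero then $j>0$, so it is not a unit of $O'$. Thus $O'$ dominates $O_s$, and $\ord'\ge\ord_s$ on $\hat O_s[1/x]$. Now write $g=\varepsilon x^iy^k+g_1$, with $\varepsilon$ a unit of $\hat O_s$ and $\ord_s(g_1)>\ord_s(g)$.
\end{proof}

The next lemma is a standard part of MacLane's theory \cite{M}.

\begin{Lemma}\label{LemmaML}
Let $\omega$ be a valuation of a rational function field $L(w)$.
\begin{enumerate}
\item[1.] Suppose that $T\in L[w]$ has least degree among the polynomials whose initial form is transcendental over the graded ring $\gr_\omega L$. If $P=\sum P_iT^i$ with $\deg P_i<\deg T$, then $\ini_\omega(P)$ is the sum of the $\ini_\omega(P_i)\ini_\omega(T)^i$ of least value. Hence, if $Q\in L[w]$ has transcendental initial form, the value group is generated by $\omega(Q)$ and the values of the polynomials of degree less than $\deg Q$.
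\item[2.] Suppose that the value group is $\Lambda\oplus\ZZ$, and that $\omega(L^*)$ is a subgroup of finite index $\delta$ in $\Lambda$. If $P\in L[w]$ and the second component of $\omega(P)$ is $k$, then $\deg P\ge|k|\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In 1 the $\ini_\omega(P_i)$ are algebraic over $\gr_\omega L$, so there is no cancellation. For the last assertion, either $\deg T<\deg Q$ or we may take $T=Q$.

For 2, let $T$ have least degree among the polynomials with value outside $\Lambda$. The nonzero terms $P_iT^i$ have distinct values, so $\omega(P)=\omega(P_i)+i\omega(T)$ for some $i$. It follows that the second component of $\omega(T)$ is $\pm1$, and that $\deg P\ge|k|\deg T$. It also follows that the values of the polynomials of degree less than $\deg T$ form a semigroup which generates $\Lambda$. They therefore represent all $\delta$ classes modulo $\omega(L^*)$. Polynomials in distinct classes are linearly independent over $L$, so $\deg T\ge\delta$.
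\end{proof}

\begin{Theorem}\label{TheoremForm}
Let $R$ be the local ring of a model at a boundary point, with regular parameters $u,v,w$ such that $u=0$ is a boundary component. Suppose that $O_s$ dominates $R$, and that $0\ne g\in\kk[u,v]$ is not monomial in $O_s$.
\begin{enumerate}
\item[1.] If $y$ divides $\ini_s(g)$, then $\ini_s(g)\sim y^k$. If $z$ divides $\ini_s(g)$, then $\ini_s(g)\sim z^j$.
\item[2.] Suppose that $s\notin\ZZ$ and that neither $y$ nor $z$ divides $\ini_s(g)$. Let $j$ be the order in $z$ of $\ini_s(g)|_{y=0}$, and $k$ the order in $y$ of $\ini_s(g)|_{z=0}$. Then $j<k$.
\item[3.] If $s=0$, then $\ini_0(g)\sim y^k$ for suitable parameters of $S$.
\item[4.] If $S$ dominates $R$, $s>0$ and $z$ divides $\ini_s(g)$, then $\ini_s(g)$ does not involve $y$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take positive integers $b_1,b_2$ and a small irrational $\epsilon>0$. Let $\omega$ be the monomial valuation giving $x,y,z$ the weights $1$, $s+\epsilon b_1$, $\epsilon b_2$. Then $\ini_\omega(g)$ is the part of $\ini_s(g)$ on which $b_1\deg_y+b_2\deg_z$ is least. The graded ring of $O_s[1/x]$ is $G=\kk[x^{\pm1},y,z]$. Up to units, its irreducible homogeneous elements are $y$, $z$ and the binomials
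$$
y^{k'}-cx^{sk'}z^{j'},\qquad c\in\kk^*,
$$
where $(-sk',k',-j')$, with $k',j'>0$, generates the lattice of exponents of weight zero. We claim:
\begin{enumerate}
\item[$(*)$] $\ini_\omega(g)$ is a unit times a power of one irreducible element $\phi$. If $\phi$ is a binomial, then $k'=1$ or $j'=1$.
\end{enumerate}

The valuation $\omega$ is real and is positive on the maximal ideal of $R$. By Lemma \ref{LemmaUFD}, every homogeneous element of $G$ is thus a unit times the initial form of a polynomial in $u,v,w$. Let $L=\kk(u,v)$, and let $G_0\subset G$ be the ring of elements algebraic over $\gr_\omega L$. It has transcendence degree at most 2. It contains $\ini_\omega(g)$, and it contains $x^{\pm1}$ because $u$ is monomial.

As $G_0\ne G$, there is a polynomial $T$ as in 1 of Lemma \ref{LemmaML}, and we can take $T\in\kk[u,v,w]$. Every element of $G$ is then a polynomial in $\ini_\omega(T)$ over the quotient field of $G_0$. The degree of this polynomial is additive on products, and it vanishes exactly on $G_0$. So every factor of a nonzero element of $G_0$ lies in $G_0$.

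Two nonassociate irreducible homogeneous elements are algebraically independent over $\kk(x)$. Hence the homogeneous elements of $G_0$ are units times powers of a single $\phi$, which is the first part of $(*)$.

Since $\ini_\omega(T)$ has degree 1, it is an element of $G_0$ times an irreducible element $\phi'$. The value group is generated by the values of $x,\phi,\phi'$. Modulo $\omega(x)$ this group is $\ZZ^2/(k',-j')$, and the class of a binomial is a multiple both of the class of $y$ and of the class of $z$. If $\phi$ is a binomial, then $\ZZ^2/(k',-j')$ is therefore generated by $(1,0)$ or by $(0,1)$. So $j'=1$ or $k'=1$, and $(*)$ is proved.

By $(*)$, the Newton polygon of $\ini_s(g)$ in $y,z$ has no vertex off the axes. This gives 1. In 2, the polygon has a single edge, from $y^k$ to $z^j$. Choose $b_1,b_2$ to select it, so that $j/k=j'/k'$. As $sk'\in\ZZ$ we have $k'>1$, and hence $j'=1$.

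For 3, write $\ini_0(g)=x^ih(y,z)$, let $k$ be the order of $h$, and choose $y,z$ so that $h(y,0)$ has order $k$. If $y$ divides $h$, we are done by 1. Otherwise $(*)$ shows that the form of the single edge is a constant times $(y-cz^{j'})^k$. Replace $y$ by $y-cz^{j'}$ and repeat. The exponent $j'$ increases, so in the limit $h$ is a unit times the $k$-th power of a formal parameter. The reduced curve $h=0$ is then nonsingular, which proves 3.

If 4 failed, then $\ini_{s'}(g)$ would be divisible by $yz$ for $s'$ slightly less than $s$. This contradicts 1.
\end{proof}

\section{Tubes and their degrees}\label{SecTubes}

\begin{Definition}\label{DefTube}
Suppose that $\nu$ dominates a 1-ring $S$ with parameters $x,y,z$, and let $l\ge1$ be an integer. The {\bf tube} $(S,y,l)$, its length $\lambda$ and its {\bf end} $S'$ are defined in the following two cases.
\begin{enumerate}
\item[1.] If $\nu(y)>l\nu(x)$, then $\lambda=l$ and $S'$ is the localization of $S[y/x^l]$ at the center of $\nu$.
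\item[2.] If $\nu(y)=\lambda\nu(x)$ with $\lambda\le l$ rational, then $S'$ is the localization of $S[x^iy^j\mid i+j\lambda\ge0]$ at the center of $\nu$.
\end{enumerate}
The {\bf levels} of the tube are the rational numbers $s$ with $0\le s<\lambda$.
\end{Definition}

Write $\lambda=b/n$ in lowest terms and $\xi=y^n/x^b$. Then $S'$ has parameters $x',\xi-c,z$ with $c\in\kk$, where $c=0$ exactly in case 1. Up to scale, its valuation is $\ord_\lambda$. It dominates $O_s$ for each level $s$, and the maximal ideal of $O_s$ maps into $(x',z)$. A level ring which dominates $S$ and is dominated by $\nu$ dominates $S'$ if and only if $(y,x^l)$ is principal in it.

For each point $q\in D_Y$ we fix, once and for all, regular parameters $u,v,w$ of $R=\cO_{Y,q}$ such that $u=0$ is a component of $D_Y$. We put $L=\kk(u,v)$. For a given ring or valuation, these symbols refer to the point $q$ below it.

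For every $s$, some nonzero $h\in\kk[u,v]$ is not monomial in $O_s$. Indeed, $\ord_s$ is divisorial, so by (F3) some quotient $h_1/h_2\in L$ has transcendental residue. If $h_1$ and $h_2$ are monomial, then $h_1-ch_2$ is not, for a suitable $c\in\kk$.

Apply Theorem \ref{TheoremForm} to products of such elements. We see that either $\ini_s(h)\sim y^k$ with $k>0$ for all nonmonomial $h\in\kk[u,v]$, or $y$ divides none of the forms $\ini_s(h)$. We call $s$ \emph{vertical} in the first case and \emph{horizontal} in the second. We also see that for $s=0$ all these forms define the same nonsingular curve germ $F_S$ in $x=0$. Thus $0$ is vertical exactly when $F_S$ is the curve $y=0$.

Suppose that $s$ is horizontal and that $h$ is not monomial in $O_s$. Let $s_0\geq 0$ be the least number such that $y$ does not divide $\ini_{s_0}(h)$. Then the numbers below $s_0$ are vertical and all others are horizontal. If $s_0>0$, then $\ini_{s_0}(h)$ involves $y$. When $s_0<\lambda$, we call $s_0$ the \emph{first horizontal level} of the tube.

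\vskip .1truein
We need some notation for 1-rings over 2-points. Let $S=S(X,\nu)$, where the center of $\nu$ on $X$ is a 2-point $p$ with regular parameters $x_1,x_2,y$ and boundary $x_1x_2=0$. Let $\rho=(\rho_1,\rho_2)$ be the orders of $x_1,x_2$ along the boundary of $S$. For $\sigma\in\QQ^2$ write $x^\sigma=x_1^{\sigma_1}x_2^{\sigma_2}$ and $\sigma(\rho)=\sigma_1\rho_1+\sigma_2\rho_2$. The ring $S$ has parameters $x,y,z$, where $x$ is a Laurent monomial in $x_1,x_2$ and
$$
z=t-c,\qquad t=x_1^{\rho_2}/x_2^{\rho_1},\qquad c\in\kk^*.
$$
Here $\ord_s$ is the monomial valuation at $p$ with weights $(\rho_1,\rho_2,s)$. Let $\kappa\in\ZZ^2$ be such that $u$ is $x^\kappa$ times a unit at $p$.

\begin{Definition}\label{DefFrac}
The first horizontal level $s_0$ of a tube $(S,y,l)$ is {\bf fractional} if $s_0>0$ and one of the following holds.
\begin{enumerate}
\item[1.] $s_0\notin\ZZ$.
\item[2.] $S$ lies over a 2-point as above, $s_0=\sigma(\rho)$ with $\sigma\notin\ZZ^2$, and some $h\in\kk[u,v]$ has initial form $x^\eta F(y/x^\sigma)$ for $\ord_{s_0}$. Here $F$ is a nonconstant polynomial with $F(0)\ne0$, and $\eta,\kappa$ are linearly independent.
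\end{enumerate}
\end{Definition}

We call $S$ \emph{deep} if $u,v,w\in xS$. A 1-ring which dominates a deep 1-ring is deep. \emph{In the rest of this section $S$ is deep.} Every element of $R$ then has the same initial form for $\ord_s$ as some polynomial in $u,v,w$. So a valuation refining $\ord_s$ has the same value group on $L(w)$ as on $K$.

A \emph{base ring} of $O_s$ is a normal local ring $A$, essentially of finite type over $\kk$ and dominated by $O_s$, with $\kk[u,v]\subset A\subset L$. Its completion $\hat A$ is a normal domain of dimension 2, which embeds in $\hat O_s$ by Zariski's subspace theorem (Theorem 10.14 of \cite{Ab2}). A \emph{polynomial at $O_s$} is an element of $\hat A[w]$ for some base ring $A$, and its degree is its degree in $w$. It remains a polynomial at every level ring dominating $O_s$.

\begin{Definition}\label{DefDeg}
An {\bf equation} at $O_s$ is a polynomial at $O_s$ which is $y$ times a monomial element. If a tube $\tau$ has a first horizontal level $s_0$, then $\delta(\tau)$ is the least degree of an equation at $O_{s_0}$.

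A {\bf slice} at $S$ is a nonzero polynomial $Q$ at $S$ such that $Q^a/u^i$ is not constant on $F_S$, where $a=\ord_0(u)$ and $i=\ord_0(Q)$. The least degree of a slice is denoted by $e(S)$.
\end{Definition}

Let $s$ be horizontal, and let $\omega_s$ be the rank 3 valuation obtained by refining $\ord_s$ by the order in $y$ and then by the order in $z$. Its value group is $\Lambda\oplus\ZZ$, where $\Lambda$ is generated by the values of $x$ and $z$, and the second component is the order in $y$. Suitable powers of $u$ and of a nonmonomial $h$ have a quotient $\theta\in L$ which is a nonunit of $O_s$ with $\ord_s(\theta)=0$. The values of $u$ and $\theta$ are independent elements of $\Lambda$. So $\omega_s(L^*)$ is a subgroup of $\Lambda$ of finite index, which we denote by $\delta_L$.

\begin{Lemma}\label{LemmaEq}
Suppose that $s$ is horizontal.
\begin{enumerate}
\item[1.] There is an equation at $O_s$ of degree at most $\delta_L$. Every equation has positive degree.
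\item[2.] If $P$ is a polynomial at $O_s$ and $\ini_s(P)\sim y^k$ with $k\ge1$, then there is an equation at $O_s$ of degree at most $(\deg P)/k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Every base ring is dominated by a base ring $A$ containing $\theta$. Let $B=\hat A$. By (F3), the values of $B$ under $\omega_s$ generate a subgroup of $\Lambda$, of index $\delta_B\le\delta_L$. Hence $w$ is transcendental over $B$, and 2 of Lemma \ref{LemmaML} gives $\deg P\ge k\delta_B$ for $P\in B[w]$ as in 2. It remains to find an equation of degree at most $\delta_B$.

Setting $y=0$ maps $\hat O_s$ onto $H=\kk[[x,z]]$, and this map is injective on $B$. The images of $u,\theta$ are a system of parameters, so $H$ is finite over $B$. The only prime of $H$ over $xH\cap B$ is $xH$, since such a prime contains $u$. So the degree of $H$ over $B$ is the ramification index of $xH$ times its residue degree. As $\kk$ is algebraically closed, this residue degree is the ramification index of the order in $z$. Thus $H$ has degree $\delta_B$ over $B$.

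Let $Q$ be the minimal polynomial over $B$ of the image of $w$ in $H$. It is a Weierstrass polynomial of degree at most $\delta_B$, and $y$ divides $Q$ in $\hat O_s[1/x]$. By Lemma \ref{LemmaUFD}, some $y_0\in R$ is $y$ times a monomial element. Divide $y_0\in\kk[[u,v,w]]\subset B[[w]]$ by $Q$. The remainder has degree less than $\deg Q$ and vanishes in $H$, so it is zero. Thus $Q$ also divides $y$ in $\hat O_s[1/x]$, and $Q$ is an equation.
\end{proof}

In particular $e(S)$ is finite: if $F_S$ is the curve $z=0$, then an equation at $O_0$ is a slice.

\begin{Lemma}\label{LemmaMono}
Let $\tau=(S,y,l)$ be a tube with end $S'$. If all levels of $\tau$ are vertical, then $e(S')\le e(S)$. Otherwise $e(S')\le\delta(\tau)$.
\end{Lemma}

\begin{proof}
Suppose that all levels are vertical. If $F_{S'}$ were the curve $z=0$, then $z$ would divide $\ini_\lambda(h)$ for some $h\in\kk[u,v]$. By 4 of Theorem \ref{TheoremForm}, this form would not involve $y$, and the levels just below $\lambda$ would be horizontal. So $z$ is not constant on $F_{S'}$. If $Q$ is a slice at $S$, then $Q^a/u^i$ is a nonconstant series in $z$ modulo $(x,y)$. It restricts to the same series on $F_{S'}$, so $Q$ is a slice at $S'$.

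Now let $s_0$ be the first horizontal level. If $h\in\kk[u,v]$ is not monomial in $O_{s_0}$, then $\ini_\lambda(h)\sim z^j$ with $j>0$. So $F_{S'}$ is the curve $x'=z=0$, on which the units of $\hat O_{s_0}$ are constant. Let $Q$ be an equation at $O_{s_0}$. The quotient of powers of $Q$ and $u$ which has order zero on $S'$ restricts on $F_{S'}$ to a constant times a positive power of $\xi$. Hence $Q$ is a slice at $S'$.
\end{proof}

\begin{Theorem}\label{TheoremDrop}
If the first horizontal level $s_0$ of $\tau=(S,y,l)$ is fractional, then $\delta(\tau)<e(S)$.
\end{Theorem}

\begin{proof}
Let $Q\in\hat A[w]$ be a slice at $S$ of degree $e(S)$. Level 0 is vertical, so $\ini_{s_0}(Q)$ does not involve $y$, and the residue $r$ of $Q^a/u^i$ for $\ord_{s_0}$ is a nonconstant function of $z$. For the same reason, the maximal ideal of $A$ lies in $(x,y)$, so $\ord_{s_0}$ is positive on it. By approximating the coefficients we may replace $Q$ by an element of $L[w]$ with the same degree and the same initial form for $\ord_{s_0}$. By Lemma \ref{LemmaEq}, it suffices to prove that $\delta_L<\deg Q$ at level $s_0$.

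\vskip .1truein
\noindent{\bf Case 1. Suppose that $s_0\notin\ZZ$.} Let $\omega$ be the refinement of $\ord_{s_0}$ by $-\deg_y$. Take $h\in\kk[u,v]$ such that $\ini_{s_0}(h)$ involves $y$. The initial forms of $u,Q,h$ for $\omega$ are algebraically independent, so $\ini_\omega(Q)$ is transcendental over $\gr_\omega L$. We have $\ord_{s_0}(Q)\in\ZZ$. By 1 of Lemma \ref{LemmaML}, some $P\in L[w]$ with $\deg P<\deg Q$ has $\ord_{s_0}(P)\notin\ZZ$. The second component of $\omega_{s_0}(P)$ is then nonzero, and 2 of Lemma \ref{LemmaML} gives $\delta_L\le\deg P$.

\vskip .1truein
\noindent{\bf Case 2. Suppose that 2 of Definition \ref{DefFrac} holds.} Now $\ini_{s_0}(Q)$ is a rational function of $x_1,x_2$, and $r$ is a nonconstant rational function of $t$. Let $h_1\in\kk[u,v]$ be a common denominator of the coefficients of $Q$. If $r$ had a pole at some $c'\in\kk^*$, then $\ini_{s_0}(hh_1)$ would be divisible by $t-c'$ and would involve $y$. This contradicts 4 of Theorem \ref{TheoremForm} for the 1-ring at $t=c'$. So $r$ has a pole at $t=0$ or at $t=\infty$.

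Let $\omega$ be the rank 2 monomial valuation with weights $(\rho',\sigma(\rho'))$, where $\rho'$ is an infinitesimal perturbation of $\rho$ in the direction of this pole. It refines $\ord_{s_0}$, and its value group is $\ZZ^2+\ZZ\sigma$. The form $\ini_\omega(Q)$ is a monomial in $x_1,x_2$ whose exponent is independent of $\kappa$, while $\ini_\omega(h)=x^\eta F(y/x^\sigma)$ involves $y$. So again $\ini_\omega(Q)$ is transcendental over $\gr_\omega L$, and some $P\in L[w]$ with $\deg P<\deg Q$ has $\omega(P)\notin\ZZ^2$.

Refine $\omega$ by the order in $y$. The value group becomes $\ZZ^2\oplus\ZZ$, and $u,h$ have the values $\kappa,\eta\in\ZZ^2$. So the values of $L$ form a subgroup of finite index $\delta'$ in $\ZZ^2$. By 2 of Lemma \ref{LemmaML}, $\delta'\le\deg P$.

Finally we show that $\delta_L\le\delta'$. The refinement of $\ord_{s_0}$ by the order in $y$ has residue field $\kk(t)$. The residue field $E$ of its restriction to $L$ contains a nonzero power of $t$, coming from $h$ and $u$. So $\kk(t)/E$ is totally ramified at $0$ and at $\infty$. Now $\delta_L$ and $\delta'$ are $[\ZZ:\ord_{s_0}(L^*)]$ times the ramification index of $\kk(t)/E$ at $t=c$ and at the pole, respectively.
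\end{proof}

\section{Principalization of the ideal of a free curve}

In this section $C$ is a free curve on a model $W$, and $Z\rightarrow W$ is a sequence of blow ups of possible centers which begins with the blow up of $C$. Thus $Z$ is the blow up of an ideal sheaf $\fa$ on $W$ which is trivial on $U$.

Let $(S,y,l)$ be a tube such that $S$ dominates a local ring of $W$. A level $s$ is \emph{forced, with multiplicity $\mu\geq 1$}, if
$$
\cI_CO_s=(g,x^r),\qquad\ord_s(g)<r,\qquad\ini_s(g)\sim y^\mu .
$$
In this case, by Lemma \ref{LemmaComp} and (\ref{eqP}), $\cI_C$ is not principal in any level ring dominating $S$ in which $y$ is not monomial and has value $s$.

\begin{Theorem}\label{TheoremPrin}
Let $X$ be a model which dominates $W$. There is a curve sequence $X'\rightarrow X$ such that $\cI_C\cO_{X'}$ is invertible, with the following property. If $\nu$ is simple on $X'$, then $S(X',\nu)$ is reached from $S(X,\nu)$ by a finite chain of tubes. For each of these tubes $(S,y,l)$, level 0 is forced with some multiplicity $\mu$, and one of the following holds.
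\begin{enumerate}
\item[(a)] All levels are forced with multiplicity $\mu$.
\item[(b)] $\mu\ge2$, $l=1$, and $S$ is a local ring of one of the models of the sequence.
\item[(c)] $\mu\ge2$, and the first horizontal level, if there is one, is fractional or is forced with multiplicity $\mu$. Further, if $\nu$ is simple on $Z$ and $S(Z,\nu)$ dominates $S$, then $S(Z,\nu)$ dominates the end of the tube.
\end{enumerate}
Each free center of the sequence which contains the center of $\nu$ belongs to one of these tubes. In the 1-ring of $\nu$ on the model containing it, its ideal is $(y,x^{l'})$ divided by a power of $x$, for some $l'\le l$.
\end{Theorem}

\begin{proof}
Write $\cI_C\cO_X=\cO_X(-D)\cJ$, where the zero set of $\cJ$ contains no divisor. The value of $\cI_C$ is a piecewise linear function on the cone complex of $X$. By (F2) we may assume that it is linear on each cone, so that the zero set of $\cJ$ contains no 2-curve and no 3-point. We then say that $\cJ$ is \emph{clean}.

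Locally $C$ is defined by a boundary equation and a second parameter. So $\cJ=(g,m)$, where $m$ is a monomial in the boundary equations and $g$ is that second parameter divided by such a monomial. Theorem \ref{TheoremForm} applies to $g$.

For a 1-point or 2-point $p$, let $\mu(p)$ be the order at $p$ of the restriction of $\cJ$ to the boundary component or to the 2-curve through $p$, respectively. Blowing up a 2-curve keeps $\cJ$ clean, and the points above $p$ have the same value $\mu(p)$. Let $\mu$ be the maximum of these values. If $\mu=0$ we are done, so it suffices to lower $\mu$.

By 3 of Theorem \ref{TheoremForm}, the 1-points with $\mu(p)=\mu$ form disjoint nonsingular curves. We call their closures \emph{top curves}. The 2-points with $\mu(p)=\mu$ are the \emph{top 2-points}.

\vskip .1truein
\noindent{\bf Step 1.} At a top 2-point take formal parameters $x_1,x_2,y$, with boundary $x_1x_2=0$. We use Hironaka's characteristic polygon \cite{H2}. It is the convex hull of the quadrants with corners $i/(\mu-j)$, where $x^iy^j$ ($i\in\ZZ^2$, $j<\mu$) occurs in $g$ or in $m$.

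A vertex $\alpha$ is \emph{solvable} if $\alpha\in\ZZ^2$, $m$ does not contribute to it, and the terms of $g$ which contribute to it add up with the $y^\mu$ term to a constant times $(y-cx^\alpha)^\mu$. Replacing $y$ by $y-cx^\alpha$ removes such a vertex and leaves the other vertices unchanged. Doing this in order of total degree, we reach in the limit a $y$ for which no vertex is solvable.

After blowing up 2-curves, the polygon at every top 2-point is a quadrant, with an unsolvable vertex $\alpha\ne0$. If $\alpha_1>0$, then $x_1=y=0$ is the only top curve germ in $x_1=0$. If $\alpha_1=0$ there is none, for otherwise $g|_{x_1=0}$ would be a unit times a $\mu$-th power, and $\alpha$ would be solvable. The same holds for $x_2$. So the top curves are free, and they contain all top 2-points. These properties survive further blow ups of 2-curves.

\vskip .1truein
\noindent{\bf Step 2.} If $\Gamma$ is a top curve with $\cJ\subset\cI_\Gamma^\mu$, we blow it up. Let $x_1=y=0$ be local equations of $\Gamma$. At a 2-point the condition says that $\alpha_1\ge1$.

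We have $g\in(x_1,y)^\mu$, and $g$ is a unit times $y^\mu$ modulo $x_1$. So the new $\cJ$ vanishes only in the chart $y=x_1y'$, where $g/x_1^\mu$ restricts to a polynomial of degree $\mu$ in $y'$ on each fiber over $\Gamma$. Thus $\cJ$ stays clean and $\mu$ does not increase. There is at most one new top curve, and it dominates $\Gamma$.

Over a 2-point, the vertex becomes $\alpha-(1,0)$ and stays unsolvable. If it is zero there is no top 2-point in the fiber, and otherwise $y'=0$ is the only one. So the conclusions of Step 1 persist. The order of $m$ along the boundary component drops by $\mu$, so after finitely many such blow ups no top curve satisfies $\cJ\subset\cI_\Gamma^\mu$.

Along $\nu$, each of these blow ups is trivial or is a tube with $(y,x^l)=(y,x_1)S$. Such a tube has type (a).

\vskip .1truein
\noindent{\bf Step 3.} Now $\alpha\in[0,1)^2-\{0\}$ at each top 2-point $p$. Let $\beta=(\lceil\alpha_1\rceil,\lceil\alpha_2\rceil)$. The union of the top curves has the ideal $(y,x^\beta)$. Multiplying $y$ by a unit and adding a multiple of $x^\beta$ does not change the polygon, so we may take $y\in\cO_{X,p}$. Let $H$ be the surface $y=0$. We make two further subdivisions, keeping this $y$.

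If some nonzero element of $\kk[u,v]$ vanishes on $H$, then all levels over $p$ are vertical, and we put $h=1$. Otherwise $\kk(H)$ is finite over $L$. An infinite sequence of 2-points over $p$, under repeated blow ups of 2-curves, then defines a valuation of $\kk(H)$ which has rational rank 2 on $L$. So at some point of the sequence there is an $h\in\kk[u,v]$ such that $h|_H$ is a unit times $x^\eta$, with $\eta$ and $\kappa$ independent. By K\"onig's lemma, after finitely many blow ups of 2-curves there is such an $h$ at every 2-point over $p$.

Next consider the Newton polyhedron of the ideal $h\cJ\fa$ in $x_1,x_2,y$. By blowing up 2-curves, subdivide the quadrant of the weights $\rho$ along the projections of the rays of its normal fan. At each top 2-point there are then finitely many $\sigma\in\QQ^2$, the \emph{walls}, with the following properties. Any two walls are comparable in the coordinatewise order. For positive weights $(\rho,s)$, the face of least weight is a vertex, unless $s=\sigma(\rho)$ for a wall $\sigma$, in which case it is an edge parallel to $(-\sigma,1)$. The faces of the three factors $h$, $\cJ$, $\fa$ are therefore vertices or such edges as well.

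We now repeat Step 2. This divides $y$ by monomials and translates the walls by lattice vectors. Afterwards we again have $\alpha\in[0,1)^2-\{0\}$ at each top 2-point, and $\alpha$ is a wall.

\vskip .1truein
\noindent{\bf Step 4.} If no top curve is left, $\mu$ has dropped. Otherwise $\mu\ge2$. We blow up the strict transforms of all the top curves, one after the other, and then make $\cJ$ clean again.

If the center of $\nu$ is a 1-point of a top curve, this gives a tube of type (b). If it is a top 2-point, we blow up $x_1=y=0$, and then $x_2=y/x_1=0$ if $\beta=(1,1)$, up to the order of the indices. These blow ups are monomial in $x_1,x_2,y$, and together they give the tube $(S,y,\beta(\rho))$.

We show that $\mu$ has dropped. It suffices to bound the multiplicity $\mu'$ of the curve defined by $\ini_\lambda(g)$ at the end $S'$ of one of these tubes, assuming that $\ord_\lambda(g)<\ord_\lambda(m)$. For $s>0$ the form $\ini_s(g)$ has degree at most $\mu$ in $y$.

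Take first a tube of type (b). If the curve is not $z=0$, then $\mu'$ is at most the degree in $\xi$ of $\ini_\lambda(g)$. For $\lambda<1$ this degree is at most $\mu/2$. For $\lambda=1$ it is less than $\mu$, because $\cJ\not\subset(x,y)^\mu$.

If the curve is $z=0$, then by Theorem \ref{TheoremForm} the form $\ini_\lambda(g)\sim z^{\mu'}$ does not involve $y$. Let $s\in(0,\lambda)$ be the largest number such that $\ini_s(g)$ involves $y$. Then $\ini_s(g)|_{y=0}=\ini_\lambda(g)$, and $z$ does not divide $\ini_s(g)$, by 4 of Theorem \ref{TheoremForm}. Part 2 of that theorem gives $\mu'<\mu$.

Over a 2-point, $\ini_\lambda(g)$ is a monomial times a polynomial in $(y/x^\sigma)^n$, where $\sigma$ is a wall and $n$ is its order modulo $\ZZ^2$. The exponent of $(y/x^\sigma)^n$ is primitive, so the level sets of this function are reduced. If $\lambda<\alpha(\rho)$, then $g$ is monomial in $S'$. If $\lambda=\alpha(\rho)$, then $n\ge2$ and $\mu'\le\mu/n$. If $\lambda>\alpha(\rho)$, then the degree in $y$ is less than $\mu$. So $\mu'<\mu$ in all cases.

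\vskip .1truein
\noindent{\bf Step 5.} It remains to show that the tubes $(S,y,\beta(\rho))$ of Step 4 have type (c). Their levels $s<\alpha(\rho)$ are forced with multiplicity $\mu$.

Suppose that there is a first horizontal level $s_0$, and that $s_0\ge\alpha(\rho)$. A level at which the face of $h$ does not contain $x^\eta$ is vertical. A level at which it does is horizontal, since a suitable $h^a-cu^i$ then has an initial form which is neither a unit nor divisible by $y$. So $s_0=\sigma(\rho)$ for a wall $\sigma\ge\alpha$, and the initial form of $h$ is as in Definition \ref{DefFrac}. If $\sigma$ were integral, we would have $\sigma\ge\beta$, and $s_0$ would not be a level. Thus $s_0$ is fractional.

Now suppose that $S_Z=S(Z,\nu)$ dominates $S$ but not the end of the tube. Then $y$ is not monomial in $S_Z$ and has a value $s<\beta(\rho)$, and $S_Z$ dominates $O_s$. As $\cI_CS_Z$ is principal, we have $s\ge\alpha(\rho)>0$.

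Consider positive weights $(\rho',s')$. If the face of $\fa$ contains a vertex free of $y$, then $\fa$, and hence $\cI_C$, is principal in the corresponding level rings. This does not happen for $s'<\alpha(\rho')$. It does happen for large $s'$, because $\fa$ contains a power of $x_1x_2$. So there is a wall $\psi\ge\alpha$ such that the face of $\fa$ contains a vertex $x^\zeta$ free of $y$ exactly when $s'\ge\psi(\rho')$.

The elements of $\fa$ of least value for $\ord_s$ have initial forms $\sim y^k$. Since $\fa S_Z$ is generated by a monomial element, Lemma \ref{LemmaComp} shows that $k=0$ for one of them. Thus $s\ge\psi(\rho)$, and $O_s$ dominates the local ring $N$ of
$$
\cO_{X,p}[x^iy^j\mid i\in\ZZ^2,\ j\ge0,\ i+j\psi\ge0]
$$
at its origin. We have $\fa N=x^\zeta N$, so $N$ dominates the local ring $O$ of $Z$ at the center of $\nu$. By Lemma \ref{LemmaUFD}, $O_s$ dominates $S_Z$. Hence $O_s=S_Z$, $s$ is an integer, and the residue field of $\ord_s$ is $\kk(t,y/x^s)$.

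By the construction of $S(Z,\nu)$, this field is generated by residues of elements of $O$ and of Laurent monomials in the boundary equations of $O$. These equations are units of $N[1/x_1x_2]$, so they are monomials in $x_1,x_2$ times units of $N$. Residues of elements of $N$ are constant if $s>\psi(\rho)$. If $s=\psi(\rho)$, they are functions of $(y/x^\psi)^n$, where $n$ is the order of $\psi$ modulo $\ZZ^2$. We conclude that $s=\psi(\rho)$ and $\psi\in\ZZ^2$. Then $\psi\ge\beta$, which contradicts $s<\beta(\rho)$.
\end{proof}

\begin{Corollary}\label{CorCurves}
Every model is dominated by a curve sequence over $Y$ which is composed of blow ups of 2-curves and of sequences given by Theorem \ref{TheoremPrin}.
\end{Corollary}

\begin{proof}
By (F1), the model is dominated by a sequence of blow ups of possible centers over $Y$. Starting from $Y$, we make the ideals of these centers invertible in turn. For a 2-curve we use (F2). For a free curve we use Theorem \ref{TheoremPrin}, with $Z$ its blow up.

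The ideal of a point is, near that point, the sum of the ideals of two curves which are possible centers. The free curves needed for this exist by Bertini's theorem, since nonsingular surfaces are quasi-projective. Once the ideals of both curves are invertible, the ideal of the point is locally generated by monomials, and (F2) applies.
\end{proof}

\section{Toroidalization}\label{SecTor}

Let $X$ be a model. Put $X_0=Y$ and $X_1=X$, and let $X_2\rightarrow X_0$ be a curve sequence dominating $X_1$, as in Corollary \ref{CorCurves}. Suppose that the curve sequence $X_{n+2}\rightarrow X_n$ has been constructed and factors through $X_{n+1}$. Starting from $X_{n+1}$, we make the ideals of its centers invertible in their given order. For 2-curves we use (F2), and for free curves we use Theorem \ref{TheoremPrin} with $Z=X_{n+2}$. The result is a curve sequence $X_{n+3}\rightarrow X_{n+1}$ which factors through $X_{n+2}$.

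For a valuation $\nu$ which is simple on the models in question, write $S_n=S(X_n,\nu)$, and let $\pi_n$ be the chain of tubes from $S_n$ to $S_{n+2}$. Each tube begins with a forced level. So if $S_{n+1}=S_{n+2}$, then $\pi_{n+1}$ is empty, and we have
\begin{equation}\label{eqStop}
S_{n+1}=S_{n+2}\ \Longrightarrow\ S_{n+2}=S_{n+3}.
\end{equation}

Let $O'$ be a level ring, dominated by $\nu$, which dominates $S_n$ but not $S_{n+2}$. Let $(S,y,l)$ be the first tube of $\pi_n$ whose end is not dominated by $O'$. By (\ref{eqP}) and Lemma \ref{LemmaComp}, $y$ is not monomial in $O'$, its value $s$ is a level of this tube, and $O'$ dominates $O_s$. We say that $O'$ \emph{meets} $\pi_n$ at this level. A level of $\pi_n$ is \emph{active} if it is met by some $O'$ which dominates $S_{n+1}$. We record three observations.
\begin{enumerate}
\item[(i)] A forced level of $\pi_{n+1}$ is not active, since the ideals of the centers of $X_{n+2}\rightarrow X_n$ are principal in $S_{n+2}$.
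\item[(ii)] Let $s$ be a level of a tube $(S,y,l)$ of $\pi_{n+1}$ which is forced with multiplicity $\mu$, for the center $C$. Then $O_s$ meets $\pi_n$ in the tube $(\bar S,\bar y,\bar l)$ to which $C$ belongs, and $\ini_s(\bar y)\sim y^\mu$. This follows from the last assertion of Theorem \ref{TheoremPrin}.
\item[(iii)] Suppose that $O_s$ meets a tube $(\bar S,\bar y,\bar l)$ at a vertical level. By Lemma \ref{LemmaComp}, some $h\in\kk[u,v]$ has $\ini_s(h)\sim\ini_s(\bar y)^k$ with $k>0$. So $s$ is vertical if and only if $y$ divides $\ini_s(\bar y)$.
\end{enumerate}

\begin{Lemma}\label{LemmaExcess}
Suppose that $\nu$ is simple on $X_{n+3}$ and that $S_{n+2}\ne S_{n+3}$. Then:
\begin{enumerate}
\item[1.] $\pi_{n+1}$ contains a tube of type (b).
\item[2.] $\pi_n$ or $\pi_{n+1}$ has an active horizontal level.
\item[3.] $S_{n+3}$ is deep.
\end{enumerate}
\end{Lemma}

\begin{proof}
The ring $S_{n+2}$ meets $\pi_{n+1}$ at an active level $s$ of a tube $(S,y,l)$. This tube does not have type (c), by the last condition of (c). By (i), it does not have type (a), and $s\ne0$. So it has type (b), and $0<s<1$.

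Thus $O_s$ is not a 1-ring. It is dominated by $S_{n+2}$, so it does not dominate $S_{n+2}$. It therefore meets $\pi_n$ at an active level of a tube $(\bar S,\bar y,\bar l)$. Let $\bar I$ be the ideal $(\bar y,\bar x^{\bar l})$ of this tube, which is principal in $S_{n+2}$ but not in $O_s$.

If $y$ divided $\ini_s(\bar y)$, then Theorem \ref{TheoremForm} with $R=\bar S$ would give $\ini_s(\bar y)\sim y^k$. By Lemma \ref{LemmaComp} and (\ref{eqP}), $\bar IS_{n+2}$ would not be principal. So $y$ does not divide $\ini_s(\bar y)$. By (iii), our two active levels are not both vertical, which proves 2.

We have $\ini_s(\bar y)|_{y=0}\sim z^j$ with $j>0$. In $S_{n+3}$ the value of $y$ exceeds $s$. If $z$ had value zero there, then $\bar y$ would keep its value $\ord_s(\bar y)$ and would not be monomial, so $\bar IS_{n+3}$ would not be principal. Hence $x,y,z$ all vanish on the boundary of $S_{n+3}$, which proves 3.
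\end{proof}

\begin{Theorem}\label{TheoremStop}
If $\nu$ is simple on every $X_n$, then $S_n=S_{n+1}$ for some $n\ge1$.
\end{Theorem}

\begin{proof}
Suppose not. By Lemma \ref{LemmaExcess}, $S_n$ is deep for $n\ge3$, and we consider only such $n$. Put $e_n=e(S_n)$. Let $d_n$ be the largest value of $\delta(\tau)$ on the tubes $\tau$ of $\pi_n$ which have an active horizontal level, and let $d_n=0$ if there are none. By Lemmas \ref{LemmaExcess} and \ref{LemmaEq}, $d_n$ and $d_{n+1}$ are never both zero.

Let $\tau=(S,y,l)$ be a tube of $\pi_{n+1}$ with a first horizontal level $s_0$. In each of the three types, $s_0$ is fractional or is forced with multiplicity $\mu$. If it is fractional, then $\delta(\tau)<e(S)$ by Theorem \ref{TheoremDrop}.

If it is forced, then by (ii) and (iii), $O_{s_0}$ meets a tube $\bar\tau$ of $\pi_n$ at an active horizontal level. An equation of degree $\delta(\bar\tau)$ at the first horizontal level of $\bar\tau$ is a polynomial at $O_{s_0}$ with initial form $\sim y^\mu$. By 2 of Lemma \ref{LemmaEq}, $\delta(\tau)\le d_n/\mu$.

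In both cases $\delta(\tau)\le\max\{e(S),d_n\}$. If $\tau$ has an active level, then by (i) it does not have type (a), so $\mu\ge2$ and the inequality is strict. Applying Lemma \ref{LemmaMono} to the successive tubes of $\pi_{n+1}$, we obtain
\begin{equation}\label{eqE}
e_{n+3}\le\max\{e_{n+1},d_n\},
\end{equation}
and, whenever $d_{n+1}>0$,
\begin{equation}\label{eqDrop}
d_{n+1}<\max\{e_{n+1},d_n\},\qquad e_{n+3}\le\max\{d_n,d_{n+1}\}.
\end{equation}

Thus $\max\{e_{n+1},e_{n+2},d_n\}$ does not increase with $n$, and $d=\limsup d_n$ is a positive integer. Choose $n$ and $i\ge1$ such that $d_j\le d$ for all $j\ge n$, and $d_{n+1}=d_{n+1+2i}=d$. By (\ref{eqDrop}) we have $e_{n+3}\le d$, and by (\ref{eqE}) we then have $e_{n+1+2i}\le d$. Now (\ref{eqDrop}) gives $d_{n+1+2i}<d$, a contradiction.
\end{proof}

\begin{Theorem}\label{TheoremTor}
For some $n\ge1$, the morphism $X_{n+1}\rightarrow X_n$ is the toroidal modification given by a regular subdivision of the cone complex of $X_n$.
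\end{Theorem}

\begin{proof}
Let $\Delta_n$ be the divisor on $X_{n+1}$ along which the pullback of a local generator of $\Omega^3_{X_n}(\log D_{X_n})$ vanishes as a logarithmic form. It is supported on the boundary. We claim that if $\nu$ is simple on $X_{n+1}$, then its center lies on $\Delta_n$ if and only if $S_n\ne S_{n+1}$.

Blow ups of 2-curves preserve logarithmic forms, so this can be checked on the two 1-rings. If they are equal, the form does not vanish. If they differ, then by Zariski's Main Theorem the boundary of $S_{n+1}$ is contracted. The pullback of $\frac{dx}{x}\wedge dy\wedge dz$ then has residue zero along this boundary, so it vanishes there as a logarithmic form.

Suppose that $\Delta_n\ne0$ for all $n\ge1$. In the Zariski--Riemann manifold of $Y$, let $V_n$ be the closed set of valuations whose center on $X_{i+1}$ lies in $\Delta_i$ for $1\le i\le n$. By (\ref{eqStop}), it contains every $\nu$ centered at a 1-point of $\Delta_n$, so it is not empty. By quasi-compactness (Chapter VI of \cite{ZS}), some valuation lies in all $V_n$. Passing to a composite valuation, we find such a $\nu$ with residue field $\kk$.

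This $\nu$ is simple on every $X_{n+1}$. To see this, take $\nu'$ which is simple on $X_{n+3}$ and has the same center there as $\nu$. By 1 of Lemma \ref{LemmaExcess}, the center of $\nu'$ on some model between $X_{n+1}$ and $X_{n+3}$ is a 1-point, and this point is also the center of $\nu$. We now have $S_n\ne S_{n+1}$ for all $n\geq 1$, contradicting Theorem \ref{TheoremStop}.

So $\Delta_n=0$ for some $n$, and $S(X_{n+1},\nu)=S(X_n,\nu)$ for every $\nu$ which is simple on $X_{n+1}$. The divisorial valuation given by a primitive vector of the cone complex of $X_{n+1}$ is therefore also the one given by its image in the cone complex of $X_n$, and this image is primitive. Hence the map of cone complexes is injective, and it takes each cone isomorphically onto a regular cone.

Near a point, $X_{n+1}$ maps to the nonsingular toroidal chart over $X_n$ defined by the cone of that point. This birational map contracts no divisor, so it is an open immersion. By properness the cones cover the complex of $X_n$, and the theorem follows.
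\end{proof}

\noindent{\bf Proof of Theorem \ref{TheoremA}.} Suppose first that $D_Y$ and $D_X$ are given, so that $X$ is a model. Take $n$ as in Theorem \ref{TheoremTor}. One of $X_n,X_{n+1}$ is obtained from $X$ by a curve sequence, and the other is obtained from $Y$ by a curve sequence. If $n$ is even, put $X'=X_{n+1}$ and $Y'=X_n$. If $n$ is odd, put $Y'=X_{n+1}$, and use (F2) to obtain $X'$ from $X_n$ by blowing up 2-curves until it dominates $Y'$. In both cases $f'$ is given by a subdivision, so it is toroidal.

In general, let $F\subset Y$ be a proper closed subset outside of which $f$ is an isomorphism. By (F1), we can blow up $Y$ above $F$ so that the preimage of $F$ is an SNC divisor. We can then blow up $X$ above $F$ so that it maps to this new variety, and so that the preimage of $F$ is again an SNC divisor. This reduces the theorem to the first case. \qed

\vskip .1truein
\noindent{\bf Proof of Corollary \ref{CorB}.} By (F1), we may blow up $X$ away from $U$ so that the map becomes a morphism. By the proof of Theorem \ref{TheoremA} with $F=Y-U$, we may then assume that it is given by a regular subdivision $\Sigma'$ of the cone complex $\Sigma$ of $Y$. After subdividing $\Sigma$ barycentrically and refining $\Sigma'$ by (F2), we may also assume that any two cones of $\Sigma$ meet in a single face.

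Theorem 2 of \cite{TZ} states that two smooth fans in a lattice of rank 3 with the same support have a common refinement which is obtained from each of them by smooth star subdivisions. We apply this in turn to each maximal cone $\sigma$ of $\Sigma$, taking as the two fans the restrictions to $\sigma$ of the current subdivisions of $\Sigma$ and $\Sigma'$. Each star subdivision is carried out in the whole complex.

This does not destroy agreement on a cone $\sigma'$ treated earlier. Indeed, each cone of the subdivision of $\sigma'$ has at most one 2-dimensional face in $\sigma\cap\sigma'$. The new subdivision of $\sigma'$ is thus determined by its old subdivision and by the new subdivision of $\sigma\cap\sigma'$, and these are the same on both sides.

We end with a common subdivision. It defines a 3-fold $Z$ which is obtained from both sides by blowing up 2-curves and 3-points. \qed

\end{document}
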